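\documentclass[12pt,centertags]{amsart}
\usepackage{enumerate,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\ca}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\msd}{\langle x^2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Diffusive upper bounds]{Diffusive upper bounds for the Anderson model}
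\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that transport in the Anderson model on $\Z^d$ is at most
diffusive, in every dimension and at every disorder strength, when the
single-site density is positive, regular, and satisfies a Szeg\H{o}-type
condition. Without the last condition the mean square displacement is at
most $t^{1+o(1)}$; this covers Gaussian disorder. For arbitrary bounded
non-constant disorder we exclude ballistic transport. The proofs express
the conductivity through the characteristic function of a dissipative
operator affiliated with a von Neumann algebra of finite type.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In 1958 P.~W.~Anderson \cite{An} proposed to describe an electron in a
disordered crystal by the operator
\[
H=A+V\quad\text{on }\ell^2(\Z^d),\qquad (A\psi)(x)=\sum_{y\sim x}\psi(y),
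\]
where the $V(x)$ are independent, identically distributed real random
variables. The spreading of a wave packet is measured by
\[
\msd_t=\E\sum_{x\in\Z^d}|x|^2\,\big|\langle\delta_x,e^{-\ii tH}\delta_0\rangle\big|^2 .
\]
The ballistic estimate $\msd_t\le 2dt^2$ always holds. The quantum
diffusion conjecture asserts much more: {\it for $d\ge3$ and weak disorder,
$\msd_t$ grows linearly in $t$.} In particular, one expects
\begin{equation}\label{diff}
\msd_t\le Ct,\qquad t\ge1,
\end{equation}
in all dimensions and for all non-zero disorder strengths.

Upper bounds are well understood in the localized regime (see \cite{FS},
\cite{AM}, \cite{AW}), and B.~Simon \cite{Si} showed that point spectrum is
incompatible with ballistic motion. At weak disorder, diffusion has been
established up to times given by a negative power of the coupling constant
\cite{ESY}, \cite{BDH}. For potentials that fluctuate in time it is known
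for all times \cite{KS}. For the static model outside the localized regime
we are not aware of an earlier proof even of $\msd_t=o(t^2)$.

The goal of this paper is to prove \eqref{diff}, for a class of
distributions, without any information on the spectral type of $H$. Our
starting point is the work of V.~Kostrykin, K.~A.~Makarov, and A.~Skripka
\cite{KMS}. They used Schur complements to obtain the Birman-Schwinger
principle for dissipative operators in a finite von Neumann algebra, and
recast the Birman-Krein formula as a formula for the phase of the Lifshits
characteristic function
\begin{equation}\label{S:def}
\bS=I-2\ii B^{1/2}M^{-1}B^{1/2},\qquad B=\Im M\ge0,
\end{equation}
which serves as the scattering operator. We ask what $\bS$ says about the
dynamics when the algebra is that of covariant random operators and $\tau$
is the trace per unit volume. Let $X$ be multiplication by $x_1$. For
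$M=H-E+\ii\eps$ the quantity
\begin{equation}\label{sigma}
\sigma(E,\eps)=\tfrac14\,\tau\big(|[X,\bS]|^2\big)
=\eps^2\,\E\sum_{x}x_1^2\,\big|(H-E-\ii\eps)^{-1}_{x0}\big|^2
\end{equation}
is, up to normalization, the Kubo-Greenwood conductivity (cf.~\cite{AG}).
We show that it behaves superharmonically in each single value of the
potential, once this value is allowed to be complex. Randomness can
therefore be traded for absorption.

The main result (see Theorem \ref{main}) concerns positive single-site
densities $p$ subject to a mild regularity assumption. If the Szeg\H{o}-type
condition
\begin{equation}\label{szego}
\int_1^\infty\frac{\ell(r)}{r^2}\,dr<\infty,\qquad
\ell(r)=\max_{|v|\le r}\,\log_+\frac1{p(v)},
\end{equation}
holds, then so does \eqref{diff}, and $\sigma(E,\eps)$ stays bounded as
$\eps\downarrow0$, uniformly in $E$. If \eqref{szego} fails, we still get
$\msd_t\le t^{1+o(1)}$. For Gaussian disorder the estimate reads
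\[
\msd_t\le Ct\exp\big(C\sqrt{\log t}\,\big).
\]
For Cauchy disorder of width $\eta$ it is explicit (see Theorem
\ref{drude}):
\begin{equation}\label{lloyd}
\msd_t\le\frac{4d\,t^2}{1+\eta t}.
\end{equation}

For bounded potentials we do not reach the diffusive exponent. We do prove
(see Theorem \ref{ball}) that every bounded non-degenerate distribution,
including the uniform and Bernoulli ones, satisfies
\begin{equation}\label{log}
\msd_t\le Ct^2(\log t)^{-1/9},\qquad t\ge2 .
\end{equation}
Lower bounds on transport are not addressed here.

Several ingredients are classical. P.~Lloyd \cite{Ll} observed that
averaging a single resolvent over a Cauchy potential amounts to adding an
imaginary constant to the potential. His argument does not apply to
\eqref{sigma}, which contains both the resolvent and its adjoint; Theorem
\ref{drude} shows that the identity survives as an inequality. The use of
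absorbing sites as probes goes back to M.~B\"uttiker \cite{Bu}, and the
rank-one analysis of random operators to B.~Simon and T.~Wolff \cite{SW}.
The proof of \eqref{log} is in the spirit of S.~Kotani's one-dimensional
theory \cite{Ko}. Large energies are treated in Appendix \ref{sa} by the
method of \cite{AM} and \cite{Gr}.

In what follows $\A$ is the finite von Neumann algebra of essentially
bounded random operators on $\ell^2(\Z^d)$ that are covariant under
translations, $\tau(T)=\E\,T_{00}$, and $\|T\|_2^2=\tau(T^*T)$. Scalar
products are linear in the second argument. A bar denotes entrywise complex
conjugation and $\top$ the transpose. We write $z=E+\ii\eps$ with $\eps>0$,
\[
R=(H-z)^{-1},\qquad \rho=\Im R_{00}=\eps\|R\delta_0\|^2,\qquad J=\ii[H,X].
\]
The self-adjoint operator $J$ is non-random, has purely imaginary entries,
and satisfies $\|J\|=\tau(J^2)=2$. The letters $c$, $C$ stand for positive
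constants that depend only on $d$ and the single-site distribution.

\section{The characteristic function}\label{s2}

We first recall how the conductivity controls the dynamics. Let $\mu$ be the
joint spectral measure of the vector $J\in L^2(\A,\tau)$ for left and right
multiplication by $H$ (cf.~\cite{KLM}). Thus $\mu(\R^2)=2$ and
\[
\|f_1(H)Jf_2(H)\|_2^2=\int|f_1(\la)f_2(\la')|^2\,d\mu(\la,\la').
\]
With $\omega=\la-\la'$, put
\[
F(\eps)=\int\frac{4\eps^2}{4\eps^2+\omega^2}\,d\mu .
\]

\begin{lemma}\label{dyn}
One has $\eps\sigma(E,\eps)=\eps^3\|RJR\|_2^2\le4\,\E\rho$ and
\begin{equation}\label{Fsigma}
F(\eps)=\frac{2\eps}{\pi}\int_\R\sigma(E,\eps)\,dE,\qquad
\msd_t\le2d\,t^2F(1/t).
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $XR\delta_0=[X,R]\delta_0=-\ii RJR\delta_0$.
It gives the formula for $F$, since
\[
\int_\R\frac{\eps^2\,dE}{|\la-z|^2|\la'-z|^2}=\frac{2\pi\eps}{4\eps^2+\omega^2}.
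\]
Next, $e^{\ii tH}Xe^{-\ii tH}\delta_0=\int_0^te^{\ii sH}Je^{-\ii sH}\delta_0\,ds$.
Hence
\[
\E\|Xe^{-\ii tH}\delta_0\|^2\le\int\min\{t^2,4\omega^{-2}\}\,d\mu\le2t^2F(1/t).
\]
By symmetry, all $d$ coordinates contribute equally to $\msd_t$.
\end{proof}

Now let $\La\subset\Z^d$ be a finite cube and $w=(w_x)_{x\in\La}$ a complex
potential with $\Im w_x\ge0$. On $\ell^2(\La)$ consider the dissipative
operator
\[
M=A+w-E+\ii\eps,\qquad B=\Im w+\eps,\qquad G=M^{-1}=G^\top .
\]
Its characteristic function \eqref{S:def} is unitary, because
$G^*-G=2\ii GBG^*$. In particular,
\begin{equation}\label{ward}
\sum_bB_b|G_{ab}|^2=-\Im G_{aa},\qquad \|B^{1/2}GB^{1/2}\|\le1 .
\end{equation}

\begin{defn}
The \emph{energy} of the characteristic function is
\[
\cE(w)=\tfrac14\operatorname{Tr}|[X,\bS]|^2
=\sum_{a,b\in\La}B_aB_b|G_{ab}|^2(a_1-b_1)^2 .
\]
\end{defn}

For fixed $\La$ this is a bounded function of $w$. For fixed $\eps>0$ the
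Combes-Thomas estimate (see \cite{AW}) yields
\begin{equation}\label{limit}
\sigma(E,\eps)=\lim_{\La\uparrow\Z^d}|\La|^{-1}\,\E\,\cE(V).
\end{equation}

Fix $x\in\La$. Let $G^x$ be the inverse of the restriction of $M$ to
$\La\setminus\{x\}$, extended by zero. The Schur complement formula reads
\begin{equation}\label{schur}
G=G^x+g\,\varphi\varphi^\top,\qquad g=G_{xx}=\frac1{w_x-\Sigma},
\end{equation}
where the vector $\varphi=\delta_x-G^xA\delta_x$ and the number
$\Sigma=\Sigma_x$ do not depend on $w_x$. Neither do
\[
\gamma=-\Im\Sigma=\eps+\sum_{b\ne x}B_b|\varphi_b|^2,\qquad
m_j=\sum_{b\ne x}B_b|\varphi_b|^2(b_1-x_1)^j,\quad j=1,2 .
\]
Here the expression for $\gamma$ comes from \eqref{ward}. Note that
$m_1^2\le\gamma m_2$.

\begin{thm}\label{site}
There are $\alpha\in\R$ and $\beta\in\mathbb C$, independent of $w_x$, such
that $|\beta|\le m_2$ and
\begin{equation}\label{key}
\cE(w)=\alpha-2\Im(\beta g)-2m_1^2|g|^2 .
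\end{equation}
\end{thm}

\begin{proof}
Put $\xi_a=a_1-x_1$. Expanding $(\xi_a-\xi_b)^2$ and using \eqref{ward}, we
get
\[
\cE=-2\sum_aB_a\xi_a^2\Im G_{aa}-2\sum_{a,b}B_aB_b\,\xi_a\xi_b|G_{ab}|^2 .
\]
Since $\xi_x=0$, the number $B_x$ does not occur in these sums. Insert
\eqref{schur}. The term quadratic in $g$ is $-2m_1^2|g|^2$. The terms linear
in $g$ and $\bar g$ add up to $-2\Im(\beta g)$, where
\[
\beta=u^\top\big(I+2\ii B^{1/2}\overline{G^x}B^{1/2}\big)u,\qquad
u_a=B_a^{1/2}\xi_a\varphi_a .
\]
On $\ell^2(\La\setminus\{x\})$ the matrix in parentheses is the complex
conjugate of the characteristic function of the restriction of $M$. It is
therefore unitary, and $|\beta|\le\|u\|^2=m_2$.
\end{proof}

We write $\cE_x(v)$ for the energy with $w_x$ replaced by $v$, and
$\ca_\eta(v)=\eta/(\pi(v^2+\eta^2))$ for the Cauchy density of width $\eta>0$.

\begin{cor}\label{super}
\begin{enumerate}[(i)]
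\item $\displaystyle\int_\R\cE_x(v)\ca_\eta(v)\,dv\le\cE_x(\ii\eta)$.
\item If $\kappa\in L^1(\R)$ is real and $\int\kappa=0$, then
\[
\Big|\int_\R\cE_x(v)\kappa(v)\,dv\Big|\le4m_2\Big|\int_\R\frac{\kappa(v)\,dv}{v-\Sigma}\Big| .
\]
\end{enumerate}
\end{cor}

\begin{proof}
The function $g(v)=(v-\Sigma)^{-1}$ is bounded and analytic in the closed
upper half-plane. Hence $\int g\,\ca_\eta=g(\ii\eta)$ and
$\int|g|^2\ca_\eta\ge|g(\ii\eta)|^2$, which gives (i). For real $v$ one has
$|g|^2=-\gamma^{-1}\Im g$. So
$\cE_x(v)=\alpha-2\Im\big((\beta-m_1^2/\gamma)g\big)$, and
$|\beta-m_1^2/\gamma|\le2m_2$. This gives (ii).
\end{proof}

Part (i) already settles the case of Cauchy disorder: the conductivity never
exceeds its Drude approximation.

\begin{thm}\label{drude}
Suppose that $V(0)$ has the density $\ca_\eta$, and let $\sigma_0$ be the
conductivity \eqref{sigma} for $V=0$. Then
\[
\sigma(E,\eps)\le\sigma_0(E,\eps+\eta),\qquad E\in\R,\quad\eps>0,
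\]
and \eqref{lloyd} holds for all $t>0$.
\end{thm}

\begin{proof}
Applying Corollary \ref{super} (i) at one site after another, we obtain
$\E\,\cE(V)\le\cE(\ii\eta,\dots,\ii\eta)$. The right hand side is the energy
for $w=0$ with $\eps$ replaced by $\eps+\eta$, so \eqref{limit} proves the
first claim. Since $J$ commutes with $A$, one has $F\equiv2$ for $V=0$, that
is, $\int\sigma_0(E,\eps)\,dE=\pi/\eps$. Now \eqref{Fsigma} gives
$F(\eps)\le2\eps/(\eps+\eta)$ and \eqref{lloyd}.
\end{proof}

\section{The diffusive bound}\label{s3}

For other distributions, trading randomness for absorption produces an
error. The aim of this section is to control it.

\begin{hyp}\label{hyp}
The variable $V(0)$ has a strictly positive Lipschitz density $p$ such that
\[
p(v)+(1+|v|)|p'(v)|\le C(1+|v|)^{-2}\quad\text{for a.e. }v\in\R .
\]
\end{hyp}

\begin{thm}\label{main}
Assume Hypothesis \ref{hyp}. With $\ell$ as in \eqref{szego}, let
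\[
L(t)=\int_1^\infty\min\{\ell(r),\log t\}\,\frac{dr}{r^2}.
\]
Then, for every $d\ge1$ and all $t\ge1$,
\begin{equation}\label{mainbound}
\sup_{E\in\R}\sigma(E,1/t)\le Ce^{CL(t)},\qquad \msd_t\le C\,t\,e^{CL(t)} .
\end{equation}
\end{thm}

Let us spell out the content of \eqref{mainbound}. Hypothesis \ref{hyp} and
condition \eqref{szego} are preserved when $V$ is multiplied by a non-zero
constant, so the disorder may be arbitrarily weak. Dominated convergence
shows that $L(t)=o(\log t)$, whence $\msd_t\le t^{1+o(1)}$ in all cases.
Under \eqref{szego} the function $L$ is bounded and we obtain \eqref{diff}.
Examples are densities proportional to $(1+v^2)^{-a}$ with $a\ge1$, or to
$\exp(-(1+|v|)^a)$ with $0<a<1$. For the Laplace density
$L(t)=O(\log\log t)$, and for the Gaussian density $L(t)=O(\sqrt{\log t})$.

In the proof we deform the single-site law, gradually creating an atom of
mass $s$ at the point $\ii$. The mass is taken from the real line in the
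shape of a Cauchy density truncated at a scale $n$, and $n$ can be large as
long as $s$ is small. We shall see that doubling $s$ lowers the mean energy
by a fraction $O(1/n)$ at most.

Let $E_0$ be the constant of Lemma \ref{a2}. Until further notice,
$|E|\le E_0$ and $0<\eps\le1$. Call a probability measure
$\nu=s\delta_\ii+\varrho(v)\,dv$ on $\{\ii\}\cup\R$ \emph{admissible} if
\begin{equation}\label{adm}
\varrho\ge c_1\ \text{ on }[-1,1],\qquad (1+v^2)\varrho(v)\le C_1\ \text{ on }\R ,
\end{equation}
where $c_1,C_1>0$ are fixed constants that depend only on $p$. We write
$\E_\nu$ for the expectation when the $w_x$, $x\in\La$, are independent with
law $\nu$. Let $\widetilde G^{x}$ be the matrix $G$ with $w_x$ replaced by
$\ii$, and put
\begin{align*}
r_x&=|\ii-\Sigma_x|=|\widetilde G^x_{xx}|^{-1}\ge1,\\
T_x&=\frac{m_2}{r_x^2}=\sum_{b\ne x}B_b(b_1-x_1)^2|\widetilde G^x_{xb}|^2 .
\end{align*}
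Thus $T_x$ measures the energy carried by an absorber placed at $x$. The
next lemma says that little of it comes from large values of $\Sigma_x$.

\begin{lemma}\label{tail}
If $\nu$ is admissible and $K\ge1$, then
\[
\sum_{x\in\La}\E_\nu\big[T_x;\,r_x\ge K\big]\le\frac CK\sum_{x\in\La}(1+\E_\nu T_x).
\]
\end{lemma}

\begin{proof}
We may assume that $K$ exceeds a large constant. Fix $x$ and abbreviate
$\widetilde G=\widetilde G^x$. Let $\cN$ consist of $x$ and its neighbors in
$\La$, and let $\E_\cN$ be the average over the $w_y$ with $y\in\cN$. Denote
by $G^0$ the matrix $G$ with $w_y=\ii$ for all $y\in\cN$. Put
\[
Z=\sum_{y\in\cN}\sum_{b\notin\cN}B_b(b_1-x_1)^2|G^0_{yb}|^2,\qquad
U=\sum_{y\sim x}|w_y-\ii|^2|\widetilde G_{xy}|^2 .
\]
The quantity $Z$ does not depend on the potential in $\cN$. We claim that
\begin{align}
T_x&\le K^{-1}+CUZ\quad\text{if }r_x\ge K,\label{t1}\\
\E_\cN[U;\,r_x\ge K]&\le C/K,\label{t2}\\
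Z&\le C\sum_{y\in\cN}(1+\E_\cN T_y).\label{t3}
\end{align}
These three estimates prove the lemma after summation over $x$.

To prove \eqref{t1}, suppose that $|\widetilde G_{xx}|\le1/K$ and consider
the equation
\[
(\ii+\ii\eps-E)\widetilde G_{xx}+\sum_{y\sim x}\widetilde G_{xy}=1 .
\]
By \eqref{ward}, a neighbor with $w_y=\ii$ has $|\widetilde G_{xy}|^2\le1/K$.
For large $K$ the neighbors with real $w_y$ must therefore contribute at
least $1/2$ in modulus, so that $U\ge1/(8d)$. The resolvent identity
\[
\widetilde G_{xb}=G^0_{xb}-\sum_{y\sim x}\widetilde G_{xy}(w_y-\ii)G^0_{yb}
\]
now yields
\[
|\widetilde G_{xb}|^2\le(1+U)\sum_{y\in\cN}|G^0_{yb}|^2\le CU\sum_{y\in\cN}|G^0_{yb}|^2 .
\]
This bounds the terms of $T_x$ with $b\notin\cN$. By \eqref{ward}, the other
terms add up to at most $1/K$.

To prove \eqref{t2}, fix $y\sim x$ and let $w_y=v$ run over $\R$. The
function $v\mapsto\widetilde G_{xx}$ has derivative $-\widetilde G_{xy}^{\,2}$.
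By \eqref{schur} at the site $y$, it is either constant or a M\"obius map,
and in the latter case it maps $\R$ injectively into a circle. The part of
any circle inside a disk of radius $1/K$ has length at most $2\pi/K$. Hence
\[
\int_{\{v:\,|\widetilde G_{xx}|\le1/K\}}|\widetilde G_{xy}|^2\,dv\le\frac{2\pi}K .
\]
Since $|v-\ii|^2\varrho(v)\le C_1$, and the atom $w_y=\ii$ contributes
nothing to the $y$-th term of $U$, we arrive at \eqref{t2}.

To prove \eqref{t3}, fix $y\in\cN$ and $b\notin\cN$. Let the potential on
$\cN$ equal $\ii$ at $y$ and a variable vector $v$ on $\cN\setminus\{y\}$.
The compression $G^0_\cN$ of $G^0$ to $\cN$ has norm at most one, by
\eqref{ward}. The resolvent identity gives
\[
\big(I+G^0_\cN(w-\ii)\big)(G_{ab})_{a\in\cN}=(G^0_{ab})_{a\in\cN}.
\]
Let $P(v)$ be the determinant of the Birman-Schwinger matrix on the left.
By Cramer's rule, $P(v)\widetilde G^y_{yb}$ is a polynomial in $v$ of degree
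at most $2d$. Its value at $v=(\ii,\dots,\ii)$ is $G^0_{yb}$. On the cube
$[-1,1]^{\cN\setminus\{y\}}$ we have $|P|\le3^{2d+1}$. Since all norms on a
finite-dimensional space are equivalent, \eqref{adm} implies
\[
|G^0_{yb}|^2\le C\int_{[-1,1]^{\cN\setminus\{y\}}}|\widetilde G^y_{yb}|^2\,dv
\le C\,\E_\cN|\widetilde G^y_{yb}|^2 .
\]
It remains to use $(b_1-x_1)^2\le2(b_1-y_1)^2+2$ and
$\sum_{b\ne y}B_b|\widetilde G^y_{yb}|^2\le1$.
\end{proof}

We say that a real Lipschitz function $\kappa$ is an \emph{error of scale}
$n\ge1$ if
\begin{equation}\label{err}
\int_\R\kappa=0,\qquad|\kappa(v)|+(n+|v|)|\kappa'(v)|\le C(n+|v|)^{-2}.
\end{equation}

\begin{lemma}\label{cost}
If $\nu=s\delta_\ii+\varrho\,dv$ is admissible and $\kappa$ is an error of
scale $n$, then
\[
\sum_{x\in\La}\E_\nu\Big|\int_\R\cE_x(v)\kappa(v)\,dv\Big|
\le\frac{C}{n(s+\eps)}\big(|\La|+\E_\nu\cE\big).
\]
\end{lemma}

\begin{proof}
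Note that $|\Sigma_x|\le r_x\le|\Sigma_x|+1$. By Corollary \ref{super} (ii)
and Lemma \ref{a1},
\[
\Big|\int_\R\cE_x(v)\kappa(v)\,dv\Big|\le C\,T_x\,\frac{r_x^2\log(2+r_x/n)}{(n+r_x)^2}.
\]
Split the expectation according to $2^j\le r_x<2^{j+1}$ and apply Lemma
\ref{tail}. Because
\[
\sum_{j\ge0}\frac{2^j\log(2+2^j/n)}{(n+2^j)^2}\le\frac Cn,
\]
the sum to be estimated is at most $Cn^{-1}\sum_x(1+\E_\nu T_x)$.

On the other hand, $\cE=\sum_xB_xT_xr_x^2\,|w_x-\Sigma_x|^{-2}$, and $T_x$
does not depend on $w_x$. The $x$-th term is at least $T_x$ if $w_x=\ii$,
and at least $\eps T_x/9$ if $w_x\in[-1,1]$. Therefore
$\E_\nu\cE\ge c(s+\eps)\sum_x\E_\nu T_x$. As $s+\eps\le2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\eps=1/t$, $|E|\le E_0$, and $\ca=\ca_1$. Fix a smooth function
$0\le\chi\le1$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For
$n\ge1$ define a probability density
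\[
q_n(v)=(\ca(v)+a_n)\chi(v/n),
\]
where the normalizing constant satisfies $0\le a_n\le Cn^{-2}$. Then
$q_n\le C_0$ for some $C_0\ge1$, and $\kappa_n=\ca-q_n$ is an error of scale
$n$. Put
\[
s_k=\frac{e^{-\ell(2^{k+1})}}{2C_0},\qquad n(s)=2^k\quad\text{for }s_{k+1}<s\le s_k,\quad k\ge0 .
\]
Note that $s_0\le1/2$ and $s_k\downarrow0$.

The first deformation is
\[
\nu_s=s\delta_\ii+\varrho_s\,dv,\qquad\varrho_s=p-\int_0^sq_{n(s')}\,ds',\qquad0\le s\le s_0 .
\]
Given $v$, let $k\ge0$ be minimal with $|v|\le2^{k+1}$. Then
$q_{n(s')}(v)=0$ for $s'>s_k$, so the subtracted term is at most
$C_0s_k\le p(v)/2$. Hence $p/2\le\varrho_s\le p$, and $\nu_s$ is admissible.
The function $f(s)=|\La|+\E_{\nu_s}\cE$ is Lipschitz. By Corollary
\ref{super} (i) and Lemma \ref{cost}, for a.e.\ $s$,
\begin{align*}
f'(s)&=\sum_{x\in\La}\E_{\nu_s}\Big[\cE_x(\ii)-\int\cE_x(v)q_{n(s)}(v)\,dv\Big]\\
&\ge\sum_{x\in\La}\E_{\nu_s}\int\cE_x(v)\kappa_{n(s)}(v)\,dv
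\ \ge\ -\frac{Cf(s)}{n(s)(s+\eps)} .
\end{align*}
Moreover,
\begin{align*}
\int_0^{s_0}\frac{ds}{n(s)(s+\eps)}
&=\sum_{k\ge0}2^{-k}\log\frac{s_k+\eps}{s_{k+1}+\eps}\\
&\le C+\sum_{k\ge0}2^{-k}\min\{\ell(2^{k+2}),\log t\}\le C+8L(t).
\end{align*}
We conclude that
\begin{equation}\label{stage1}
f(0)\le Ce^{CL(t)}f(s_0).
\end{equation}

The second deformation is the segment from $\nu_{s_0}$ to
$\nu_*=s_0\delta_\ii+(1-s_0)\ca\,dv$. It consists of admissible measures with
$s=s_0$. Its velocity
\[
(1-s_0)\ca-\varrho_{s_0}=\ca-p-\int_0^{s_0}\kappa_{n(s)}\,ds
\]
is an error of scale $1$, by Hypothesis \ref{hyp}. By Lemma \ref{cost}, the
logarithmic derivative of $|\La|+\E_\nu\cE$ along the segment is bounded in
modulus by $C/s_0$. Thus
\begin{equation}\label{stage2}
f(s_0)\le C\big(|\La|+\E_{\nu_*}\cE\big).
\end{equation}

Finally, Corollary \ref{super} (i) gives $\E_{\nu_*}\cE\le\cE(\ii,\dots,\ii)$.
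For the constant potential $\ii$ we have $\|G\|\le(1+\eps)^{-1}$, so
\begin{equation}\label{stage3}
\cE(\ii,\dots,\ii)=(1+\eps)^2\operatorname{Tr}|G[A,X]G|^2\le4|\La| .
\end{equation}
Combining \eqref{stage1}--\eqref{stage3} with \eqref{limit}, we obtain
$\sigma(E,\eps)\le Ce^{CL(t)}$ for $|E|\le E_0$. Lemma \ref{a2} covers the
remaining energies and shows that $\int_\R\sigma(E,\eps)\,dE\le Ce^{CL(t)}$.
In view of \eqref{Fsigma}, this proves \eqref{mainbound}.
\end{proof}

\section{Ballistic motion revisited}\label{s4}

If the potential is bounded, the scale $n$ cannot be taken large, and the
preceding argument gives nothing. Ballistic transport can still be excluded.
Because $\A$ is finite, the mean velocities of a particle in the remote past
and in the remote future coincide. On the other hand, changing the potential
at one site scatters the particle, and the new potential is as typical as
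the old one. The following theorem makes this conflict quantitative.

\begin{thm}\label{ball}
Suppose that $V(0)$ is bounded and not almost surely constant. Then
\eqref{log} holds for every $d\ge1$.
\end{thm}

In this section $g=R_{00}$, so that $\rho=\Im g$, and real and imaginary
parts of vectors are taken entrywise. Put
\[
\Gamma=\eps R^*JR,\qquad W=\eps\|\Gamma\delta_0\|^2,\qquad
Q=\eps\|\Re(\Gamma\delta_0)\|^2+\frac{\Gamma_{00}^2}{\rho}.
\]
Since $R$ is normal, $W=\eps^3\|RJR\delta_0\|^2\le4\rho$ and
$\E W=\eps\sigma(E,\eps)$. The quantity $Q$ measures the difference between
past and future.

\begin{lemma}\label{past}
$\displaystyle\int_\R\E Q\,dE\le C\eps F'(\eps)$.
\end{lemma}

\begin{proof}
We shall use
\begin{equation}\label{Fprime}
\eps F'(\eps)=\int\frac{8\eps^2\omega^2\,d\mu}{(4\eps^2+\omega^2)^2},\qquad
|\la-z|^2+|\la'-z|^2\ge\frac{4\eps^2+\omega^2}2 .
\end{equation}
Let $\Pi=R^*R$ and $\dot J=\ii[H,J]$. From $\overline\Gamma=-\eps RJR^*$ one
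finds $\frac12(\Gamma+\overline\Gamma)=\eps^2\Pi\dot J\Pi$. Therefore
\[
\eps\,\E\|\Re(\Gamma\delta_0)\|^2=\int\frac{\eps^5\omega^2\,d\mu}{|\la-z|^4|\la'-z|^4}.
\]
Next, let $Y=\int_0^\infty e^{-s\Pi^{-1}}\dot Je^{-s\Pi^{-1}}ds$. This is a
self-adjoint element of $\A$ with $\Pi\dot J\Pi=Y\Pi+\Pi Y$. Hence
$\Gamma_{00}=2\eps^2\Re\langle R\delta_0,RY\delta_0\rangle$, and
\[
\E\,\frac{\Gamma_{00}^2}\rho\le4\eps^3\|RY\|_2^2
=\int\frac{4\eps^3\omega^2\,d\mu}{|\la-z|^2\,(|\la-z|^2+|\la'-z|^2)^2}.
\]
By the inequality in \eqref{Fprime}, the integral over $E$ of either
integrand is at most $C\eps^2\omega^2(4\eps^2+\omega^2)^{-2}$.
\end{proof}

\begin{lemma}\label{flip}
For $K\ge1$ one has $\E[W^{3/2};\,|g|\le K]\le CK^2\,\E\sqrt Q$.
\end{lemma}

\begin{proof}
As in \eqref{schur}, write $R=R^0+g\varphi\varphi^\top$, where $R^0$ and
$\varphi$ do not depend on $v=V(0)$. Then
\[
\sqrt\eps\,\Gamma\delta_0=g\psi+\sqrt\eps\,\Gamma_{00}\overline\varphi,\qquad
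\psi=\eps^{3/2}(R^0)^*J\varphi .
\]
Since $\eps\|\varphi\|^2=\rho/|g|^2\le1/\rho$, the second summand has norm
at most $\sqrt Q$. Consequently,
\begin{equation}\label{two}
\|\Re(g\psi)\|\le2\sqrt Q,\qquad\sqrt W\le\|\Im(g\psi)\|+3\sqrt Q .
\end{equation}
Replace $v$ by an independent copy $v'$, and mark the resulting quantities
with a prime. The vector $\psi$ is unchanged, and $k=g/g'=1+(v'-v)g$. Thus
\[
|k|^2\Re(g'\psi)=(\Re k)\Re(g\psi)+(v'-v)\,\rho\,\Im(g\psi).
\]
There is $c>0$ such that $\Prob(|v'-v|\ge c\mid v)\ge c$ for all $v$. If
$|v'-v|\ge c$ and $|g|\le K$, the last identity and \eqref{two} give
\[
W^{3/2}\le4\rho\sqrt W\le CK^2\big(\sqrt Q+\sqrt{Q'}\big).
\]
Since $Q$ and $Q'$ have the same distribution, the claim follows on taking
expectations.
\end{proof}

The sites with $|g|>K$ are rare. The next lemma shows that they cannot carry
much current.

\begin{lemma}\label{land}
$\E W\le32\,\Prob(|g|>K)+2\,\big(\E[W;\,|g|\le K]\big)^{1/2}(\E\rho)^{1/2}$.
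\end{lemma}

\begin{proof}
We work in the semifinite algebra of random operators that are covariant
under translations orthogonal to $e_1$. It contains $\A$ and has the trace
$\tau_1(T)=\E\sum_{j\in\Z}T_{je_1,je_1}$. Let $\theta$ be the indicator of
$\{x_1\ge1\}$. The operator $J_0=\ii[H,\theta]$ is the part of $J$ carried by
the bonds between the layers $x_1=0$ and $x_1=1$. It has norm one, and
$\tau(JT)=\tau_1(J_0T)$ for $T\in\A$. Put $D=\eps RJ$ and $Y_0=\eps RJ_0R^*$.
Then
\[
\E W=\eps^3\tau(J\Pi J\Pi)=\Im\tau(J\,\eps R^*DR)=\Im\tau_1(DY_0).
\]
Here $\|D\|\le2$. Also $\|Y_0\|\le4$, because
$R[H,\theta]R^*=\theta R^*-R\theta+2\ii\eps R\theta R^*$.

Let $\theta_K$ be the indicator of those sites $x$ in the two layers for
which $|R_{xx}|\le K$, and let $Y_1=\eps R\theta_KJ_0\theta_KR^*$. The support
projection $P$ of $Y_0-Y_1$ has the same trace as that of
$J_0-\theta_KJ_0\theta_K$. Hence $\tau_1(P)\le4\,\Prob(|g|>K)$. Since
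$Y_0=Y_0P+Y_1(I-P)$, we get
\[
|\tau_1(DY_0)|\le8\tau_1(P)
+\|\sqrt\eps\,DR\theta_K\|_{L^2(\tau_1)}\|\sqrt\eps\,R\theta_K\|_{L^2(\tau_1)} .
\]
The squares of the two norms are $2\,\E[W;\,|g|\le K]$ and
$2\,\E[\rho;\,|g|\le K]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ball}]
Let $\eps\le1$, and let $\mathcal I$ be a bounded interval containing the
unit neighborhood of the spectrum of $H$. The integral of $\E W$ over
$E\notin\mathcal I$ is $O(\eps^3)$. Furthermore, $\int\rho\,dE=\pi$, and the
weak-type inequality for Borel transforms \cite{Lo} gives
$|\{E:|g|>K\}|\le C/K$. Integrate the estimate of Lemma \ref{land} over
$\mathcal I$. By H\"older's inequality and Lemmas \ref{flip} and \ref{past},
\begin{align*}
F(\eps)&\le C\eps^3+\frac CK+C\Big(\int_{\mathcal I}\E[W^{3/2};\,|g|\le K]\,dE\Big)^{1/3}\\
&\le C\eps^3+\frac CK+CK^{2/3}\big(\eps F'(\eps)\big)^{1/6}
\end{align*}
for every $K\ge1$. By \eqref{Fprime}, $\eps F'\le1$. Optimizing in $K$, we
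find $F\le C\eps^3+C(\eps F')^{1/10}$. As $F(\eps)\ge\eps^2F(1)>0$, the term
$C\eps^3$ can be absorbed for $\eps\le\eps_0$, with some $\eps_0>0$. Thus
$F^{10}\le C\eps F'$ on $(0,\eps_0]$. Integration gives
$F(\eps)^{-9}\ge c\log(\eps_0/\eps)$, and \eqref{Fsigma} completes the proof.
\end{proof}

\begin{rem}
The proof shows that $\mu(\{\la=\la'\})=F(0+)=0$, that is, the Drude weight
vanishes. Under Hypothesis \ref{hyp} and \eqref{szego} one has the stronger
bound $\mu(\{|\la-\la'|\le\eps\})\le C\eps$.
\end{rem}

\appendix
\section{}\label{sa}

This appendix contains two auxiliary estimates used in Section \ref{s3}.

\begin{lemma}\label{a1}
If $\kappa$ satisfies \eqref{err} and $\Sigma\notin\R$, then
\[
\Big|\int_\R\frac{\kappa(v)\,dv}{v-\Sigma}\Big|\le C\,\frac{\log(2+|\Sigma|/n)}{(n+|\Sigma|)^2}.
\]
\end{lemma}

\begin{proof}
By scaling we may take $n=1$. Suppose that both endpoints of an interval
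$\Delta$ are at a distance comparable to $|\Delta|$ from $\Sigma$. For a
Lipschitz function $k$ we then have
\begin{equation}\label{lip}
\Big|\int_\Delta\frac{k(v)\,dv}{v-\Sigma}\Big|\le C\sup_\Delta\big(|k|+|\Delta|\,|k'|\big),
\end{equation}
as one sees by subtracting the value of $k$ at the point of $\Delta$ nearest
to $\Sigma$. Taking $k=\kappa$ and $\Delta=[-4,4]$ settles the case
$|\Sigma|\le2$.

Let $|\Sigma|>2$. Since $\int\kappa=0$, the integral equals
$\Sigma^{-1}\int k(v)(v-\Sigma)^{-1}dv$ with $k(v)=v\kappa(v)$. By
\eqref{lip}, the two intervals where $|\Sigma|/4\le|v|\le4|\Sigma|$
contribute $O(1/|\Sigma|)$ to the last integral. Elsewhere the integrand is
at most $C(1+|v|)^{-1}(|v|+|\Sigma|)^{-1}$ in modulus, which contributes
$O(|\Sigma|^{-1}\log|\Sigma|)$.
\end{proof}

\begin{lemma}\label{a2}
Assume Hypothesis \ref{hyp}. There is $E_0=E_0(d,p)$ such that, for
$0<\eps\le1$,
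\[
\sup_{|E|\ge E_0}\sigma(E,\eps)\le C\eps,\qquad\int_{|E|\ge E_0}\sigma(E,\eps)\,dE\le C .
\]
\end{lemma}

\begin{proof}
For $|E|\ge2$ and any complex $\Sigma$ we have
\[
\int\frac{p(v)\,dv}{|v-\Sigma|^{1/2}}\le\frac C{(1+|\Sigma|)^{1/2}}
\le\frac C{|E|^{1/2}}\int_{-1}^1\frac{|v-z|^{1/2}}{|v-\Sigma|^{1/2}}\,p(v)\,dv .
\]
Let $R^0$ be the resolvent of $H$ restricted to $\Z^d\setminus\{0\}$,
extended by zero, and fix $x\ne0$. As a function of $v=V(y)$, the entry
$R^0_{xy}$ is a multiple of $(v-\Sigma)^{-1}$ for some $\Sigma$. For
$y\ne0,x$ it satisfies $(V(y)-z)R^0_{xy}=-\sum_{y'\sim y}R^0_{xy'}$. Hence,
if $|E|\ge E_0$ with $E_0$ large, the bounded function
$u(y)=\E|R^0_{xy}|^{1/2}$ obeys $u(x)\le C$ and
$u(y)\le\frac12\max_{y'\sim y}u(y')$ for $y\ne x$. It follows that
$u(y)\le C2^{-|x-y|}$.

Now $R\delta_0=R_{00}\varphi$, where $\varphi=\delta_0-R^0A\delta_0$ does not
depend on $V(0)$. Since $\varphi_0=1$,
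\[
\eps|R_{y0}|^2=\rho\,\frac{|\varphi_y|^2}{\|\varphi\|^2}\le\rho\,|\varphi_y|^{1/2}.
\]
As a function of $V(0)$, the quantity $\rho/\pi$ is a Cauchy density, so the
average of $\rho$ over $V(0)$ is at most $\pi\|p\|_\infty$. Therefore
$\eps\,\E|R_{y0}|^2\le C2^{-|y|}$, which proves the first claim.

The first claim bounds the integral over $E_0\le|E|\le a$, where
$a=E_0/\eps$. For the rest, Lemma \ref{dyn} and the Spectral Theorem give
\[
\int_{|E|>a}\sigma\,dE\le\frac4\eps\int_{|E|>a}\E\rho\,dE
\le\frac C\eps\Big(\frac\eps a+\E\min\Big\{1,\frac{\|H\delta_0\|^2}{a^2}\Big\}\Big).
\]
Since $\|H\delta_0\|^2=2d+V(0)^2$ and $p(v)\le C(1+|v|)^{-2}$, the right hand
side is at most $C/(\eps a)\le C$.
\end{proof}

\end{document}
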